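\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bH}{\mathbf H}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\setcounter{tocdepth}{1}
\title{Discrete Polynomial Carleson Operators of Radon Type}
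\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrete singular Radon transform along the paraboloid, maximally modulated by all real polynomials of a given degree, is bounded on $\ell^p$ for $1<p<\infty$. The same holds along every polynomial map $\Z^k\to\Z^m$, with maximal truncations and uniformly in the coefficients. Consequences are the Euclidean estimate asked for by Pierce and Yung, and a Wiener--Wintner theorem for singular series along polynomial orbits. The proof rests on an inverse theorem for modulated Radon averages, and on a selection of frequencies by means of stable committees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves Carleson's theorem, with polynomial phases, for discrete singular Radon transforms. Fix integers $k,d\ge1$. Write $e(t)=e^{2\pi it}$, and let $\mathcal P_d$ be the space of real polynomials on $\R^k$ of degree at most $d$. By a Calder\'on--Zygmund kernel we mean a function $K\in C^1(\R^k\setminus\{0\})$ with
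\[
|y|^k|K(y)|+|y|^{k+1}|\nabla K(y)|\le1,\qquad \sup_{0<a<b}\Big|\int_{a<|y|<b}K(y)\,dy\Big|\le1 .
\]
Our model is the discrete analogue of the operator of Pierce and Yung \cite{PY}.

\begin{thm}\label{thm:par}
For all $k,d\ge1$ and $1<p<\infty$, the operator
\[
f\longmapsto\sup_{P\in\mathcal P_d}\Big|\sum_{n\in\Z^k\setminus\{0\}}e(P(n))\,f(x-n,t-|n|^2)\,K(n)\Big|
\]
is bounded on $\ell^p(\Z^{k+1})$.
\end{thm}

No phase is excluded. In particular the supremum includes the linear polynomials and $|n|^2$, so the operator has modulation symmetries.

\subsection{A More General Theorem}
The geometry of the paraboloid plays no role in the proof.

\begin{thm}\label{thm:main}
Let $\mathbf p:\Z^k\to\Z^m$ be a polynomial map with integer coefficients and degree at most $d$. For $1<p<\infty$,
\[
\Big\|\sup_{P\in\mathcal P_d}\ \sup_{N\ge1}\Big|\sum_{0<|n|\le N}e(P(n))\,f(x-\mathbf p(n))\,K(n)\Big|\Big\|_{\ell^p(\Z^m)}\le C_{k,d,p}\|f\|_{\ell^p(\Z^m)} .
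\]
\end{thm}

For example, $\sup_\lambda|\sum_{n\ne0}f(x-n^2)e(\lambda n)/n|$ is bounded on $\ell^p(\Z)$. The lattice estimate implies the Euclidean one by rescaling.

\begin{cor}\label{cor:cont}
Let $\mathbf p:\R^k\to\R^m$ be a polynomial map of degree at most $d$. Then
\[
f\longmapsto\sup_{P\in\mathcal P_d}\ \sup_{0<a<b}\Big|\int_{a<|y|<b}e(P(y))\,f(x-\mathbf p(y))\,K(y)\,dy\Big|
\]
satisfies an a priori bound on $L^p(\R^m)$ for $1<p<\infty$.
\end{cor}

The proof also gives pointwise convergence, with one null set for all phases.

\begin{cor}\label{cor:WW}
Suppose that $K$ has integral zero over every annulus centered at the origin. Let $(\mathsf T^y)_{y\in\Z^m}$ be a measure preserving action on a $\sigma$-finite space, let $\mathbf p$ be as in Theorem \ref{thm:main}, and let $f\in L^p$, $1<p<\infty$. Then for almost every $x$, the limit
\[
\lim_{N\to\infty}\sum_{0<|n|\le N}e(P(n))\,f(\mathsf T^{\mathbf p(n)}x)\,K(n)
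\]
exists for every real polynomial $P$.
\end{cor}

\subsection{Relation to Previous Work}
The theorem of Carleson \cite{Car} and Hunt \cite{Hunt} concerns linear phases and $\mathbf p(y)=y$. Stein and Wainger \cite{SW} treated polynomial phases without linear terms. Lie \cite{Lie} and Zorin-Kranich \cite{ZK} treated all polynomial phases, building on Fefferman's method \cite{Fef}.

Pierce and Yung \cite{PY} raised the problem for the paraboloid in $\R^{k+1}$, and solved it for certain spans of homogeneous polynomials of distinct degrees. Their result was extended to other quadrics in \cite{AMPY}. A cubic phase on the parabola was treated in \cite{BGH}. Zhang \cite{Zha} and Zhu \cite{Zhu} allowed several homogeneous polynomials of the same degree, and \cite{Zhu} was the starting point of the present work. Becker \cite{Bec} and Hsu and Lie \cite{HL} treated certain proper subspaces of the span of $y_1,\dots,y_k,|y|^2$.

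The discrete theory without modulations goes back to Bourgain \cite{Bou}. Ionescu and Wainger \cite{IW} proved that discrete singular Radon transforms are bounded on $\ell^p$, and Mirek, Stein and Trojan \cite{MST1,MST2} added maximal and variational estimates. Discrete maximal modulations were studied by Krause and Lacey \cite{KL}, following a question of Pierce. Krause and Roos \cite{KR} treated the phases $\lambda|n|^{2d}$, and Krause \cite{Kra} proved a discrete form of the Stein--Wainger theorem. These results concern $\mathbf p(n)=n$. The prototype of Corollary \ref{cor:WW}, for linear phases and orbits, is due to Lacey and Terwilleger \cite{LT}.

\subsection{Outline of the Argument}
Linearize the supremum by choosing a phase $P_x$ at each point $x$. A single scale of the operator can be large if there is a polynomial $Q$ such that $P_x(n)+Q(x-\mathbf p(n))$ is nearly periodic in $n$ for many $x$. Our inverse theorem, Theorem \ref{thm:inv}, says that this is the only way. Its proof uses higher order Fourier analysis \cite{KKL,Leng,LSS}, which gives quasipolynomial bounds. We then improve the proportion of such $x$ to a polynomial bound. This improvement is what allows $p\ne2$.

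Next we divide the scales at each $x$ into levels, according to the popularity of the pair (polynomial, period) with which $P_x$ resonates. This follows the plan of \cite{Fef}. The usual selection of tiles and trees relies on a doubling geometry of frequencies, which arithmetic frequencies lack. We replace it by a theorem from voting theory \cite{JMW} and by random isolation, in the manner of \cite{VV}. Level $j$ then has norm $O(2^{-cj})$ on $\ell^2$.

Finally, level $j$ has norm $O(2^{\eps j})$ on every $\ell^p$. For $p$ near $1$ this needs a vector-valued estimate, which we obtain by applying the Ionescu--Wainger theorem to tensor products.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects notation and circle method estimates. Section \ref{sec:red} states the inverse theorem and reduces Theorem \ref{thm:main} to two propositions, which are proved in Sections \ref{sec:l2} and \ref{sec:lp}. Section \ref{sec:inv} proves the inverse theorem, and Section \ref{sec:cor} proves the corollaries.

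\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Constants $C$ (large) and $c$ (small) depend on $k$, $d$ and the exponents in use. Logarithms are to base $2$. Let
\[
\Gamma=\{\alpha\in\Z_{\ge0}^k:1\le|\alpha|\le d\},\qquad\gamma(n)=(n^\alpha)_{\alpha\in\Gamma}.
\]
Every $\mathbf p$ is an affine image of $\gamma$. By transference \cite{Cal} it suffices to treat $\mathbf p=\gamma$ on $\Z^\Gamma$.

Put $2^s\circ\xi=(2^{s|\alpha|}\xi_\alpha)$ and $\rho(y)=\max_\alpha|y_\alpha|^{1/|\alpha|}$. The function $\rho$ is subadditive. A \emph{box of scale} $s=s(I)$ is a set $I=c_I+\prod_\alpha[0,2^{s|\alpha|})\subset\Z^\Gamma$. It is \emph{dyadic} if $c_I\in2^s\circ\Z^\Gamma$. Let $\cM$ be the Hardy--Littlewood maximal operator for $\rho$, and let
\[
\cM_\gamma f(x)=\sup_{s\ge0}\E_{n\in[-2^s,2^s]^k}|f(x-\gamma(n))| .
\]
A \emph{bump at scale} $s$ is a function $2^{-ks}\psi(2^{-s}\cdot)$, where $\psi$ is supported in $[-1,1]^k$ and $\|\psi\|_{C^1}\lesssim1$. The letter $J$ denotes a finite interval of scales, and a subscript $J$ denotes summation over $s\in J$.

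A \emph{phase} is an element of $\mathcal P_d$. Constant terms only contribute unimodular factors, and we ignore them. The denominator of a rational vector or polynomial is the least common denominator of its entries. For a polynomial $P=\sum P_\beta n^\beta$ define
\[
\|P\|_s=\max_{\beta\ne0}2^{s|\beta|}|P_\beta|,\qquad
\hgt_s(P)=\min_{q\ge1}\Big(q+\max_{\beta\ne0}2^{s|\beta|}\|qP_\beta\|_{\R/\Z}\Big).
\]
If the \emph{height} $\hgt_s(P)$ is at most $M$, then $P=R+S$, where $R$ has denominator at most $M$ and $\|S\|_s\le M$.

For a polynomial $Q$ of bounded degree on $\Z^\Gamma$, define $\hgt_{x,s}(Q)$ in the same way from the coefficients of $Q(x+\cdot)$, giving the variable $y_\alpha$ the weight $|\alpha|$. Put $\hgt_I=\hgt_{c_I,s(I)}$. Heights satisfy $\hgt(P\pm P')\le\hgt(P)\hgt(P')$, and
\begin{equation}\label{eq:ht}
\begin{gathered}
\hgt_{x,s}\le\hgt_{x,s+1}\lesssim\hgt_{x,s},\qquad \hgt_s\big(Q(x-\gamma(\cdot))\big)\lesssim\hgt_{x,s}(Q),\\
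\hgt_{x',s}\lesssim\hgt_{x,s}\quad\text{if }\rho(x-x')\lesssim2^s .
\end{gathered}
\end{equation}

\subsection{Weyl's inequality}
We use the following form \cite{GT}. Let $0<\delta<1/2$, and let $B\ni0$ be a product of integer intervals of lengths $N_i\ge\delta^{-C}$. If $|\E_Be(P)|\ge\delta$, then there is $q\le\delta^{-C}$ with $\|qP_\beta\|_{\R/\Z}\le\delta^{-C}\prod_iN_i^{-\beta_i}$ for all $\beta\ne0$. Here $C$ depends on the degree and the number of variables. The same holds for averages weighted by a bump.

For an integer $W\ge1$, a residue class $r\in(\Z/W)^k$ and $Y\ge1$, put
\[
w_r(n)=W^k1_{n\equiv r},\qquad \Sigma(W,Y)=\{\theta\in(\mathbb Q/\Z)^\Gamma:W^d\theta\text{ has denominator}\le Y\}.
\]
Let $\psi_s$ be a bump at scale $s$, or the normalized indicator of $[-2^s,2^s]^k$, and let $2^s\ge WY^C$. Substituting $n=r+Wn'$ in Weyl's inequality gives
\begin{equation}\label{eq:weyl}
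\Big|\sum_n\psi_s(n)w_r(n)e(-\xi\cdot\gamma(n))\Big|\lesssim Y^{-c}
\end{equation}
unless $|2^s\circ(\xi-\theta)|\le Y$ for some $\theta\in\Sigma(W,Y)$.

For $i\in\{0,d\}$, let $\mathcal L_iQ(x,n)$ be the sum of the terms of $Q(x-\gamma(n))$ of degree greater than $i$ in $n$. The vectors $\gamma(n)$ span $\R^\Gamma$, so $\ker\mathcal L_0$ consists of the constants.

\begin{lem}\label{lem:fiber}
Let $Q$ have degree at most $D$, let $M\ge2$, and let $I$ be a box of scale $s$ with $2^s\ge M^{C_D}$. Suppose that $\hgt_s(\mathcal L_iQ(x,\cdot))\le M$ for at least $|I|/M$ points $x\in I$. Then $Q=Q'+Q''$, where $Q',Q''$ have degree at most $D$, $\mathcal L_iQ'=0$, and $\hgt_I(Q'')\le M^{C_D}$.
\end{lem}

\begin{proof}
Translate so that $c_I=0$, and pigeonhole the integer $q\le M$ in the definition of height. With $N'=c2^s/M^2$,
\[
\E_{x\in I}\big|\E_{n\in[0,N']^k}e(\mathcal L_iQ(x,qn))\big|^2\gtrsim M^{-2}.
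\]
Expand the square and apply Weyl's inequality in all variables. We get $\mathcal L_iQ=R+S$, where $R$ has denominator at most $M^C$ and the coefficients of $S$ of weight $l$ are $O(M^C2^{-sl})$. The linear map $\mathcal L_i$ is rational and preserves weight. Choose a map $\mathcal L'$ with the same two properties and with $\mathcal L_i\mathcal L'\mathcal L_i=\mathcal L_i$. Take $Q''=\mathcal L'\mathcal L_iQ$.
\end{proof}

\subsection{Operators without modulation}
Let $K_s$, $s\ge1$, be bumps at scale $s$ with integral zero. For a periodic function $w$ put $\mu_s^w=\sum_nK_s(n)w(n)\delta_{\gamma(n)}$. Discrete Radon maximal functions and maximally truncated discrete singular Radon transforms are bounded on $\ell^p$, $1<p<\infty$, uniformly in the coefficients of the polynomial map \cite{MST1}. Applying this to $\gamma$ and to $\gamma(r+W\cdot)$ gives
\begin{equation}\label{eq:MST}
\|\cM_\gamma f\|_p+\Big\|\sup_{\min J\ge\log W}|\mu_J^{w_r}*f|\Big\|_p\lesssim\|f\|_p ,
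\end{equation}
uniformly in $W$ and $r$.

Fix a smooth $\varphi$ on $\R^\Gamma$ with integral one, supported in $\{\rho\le1\}$. Let $\varphi_s$ be its $L^1$-normalized dilate to scale $s$. For a parameter $L\ge1$ and a function $\psi$ supported in $[-2^s,2^s]^k$, put
\[
\kappa_s[\psi](y)=\int\psi(t)\varphi_{s-L}(y-\gamma(t))\,dt,\qquad\kappa_s=\kappa_s[K_s].
\]
With $z=|2^s\circ\xi|$, van der Corput's lemma gives $|\widehat\kappa_s(\xi)|\lesssim\min(z,1/z)^c$. Also $\|\kappa_s(\cdot-y)-\kappa_s\|_1\lesssim\min(1,2^{L-s}\rho(y))$. So the H\"ormander integrals of the $\kappa_s$ sum to $O(L)$, and vector-valued Calder\'on--Zygmund theory \cite{BCP} gives the following.

\smallskip
\noindent\textbf{(CZ)} \emph{Let $\kappa'_s=V^{|\Gamma|}1_{y_0+V\Z^\Gamma}\,\kappa_s$, and use only scales $s\ge C(L+\log V)$. Let $\cJ$ be a family of disjoint intervals. Then $\sup_J|\kappa'_J*f|$ and $(\sum_{J\in\cJ}|\kappa'_J*f|^2)^{1/2}$ have norm $O(L)$ on $\ell^p(\Z^\Gamma;\ell^q)$, for $1<p,q<\infty$.}

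\subsection{The circle method}
Let $\Phi_sF(x)$ be the mean of $\E_IF$ over all boxes $I\ni x$ of scale $s$. This is convolution with a Lipschitz kernel at scale $s$. With $z$ as above, $\widehat\Phi_s=1+O(z)$ and $\widehat\Phi_s=O(z^{-2})$.

\begin{lem}\label{lem:embed}
Let $\bc(x)\in\C^l$ and integers $\tau(x)\ge0$ be given on a finite set $X\subset\Z^\Gamma$. Suppose that for all dyadic $I$ and $v\in\C^l$,
\[
\sum_{x\in X\cap I,\ \tau(x)\le s(I)}|\bc(x)\cdot v|^2\le\beta^2|I||v|^2 .
\]
Then $\|\bc(x)\cdot\Phi_{\tau(x)}F(x)\|_{\ell^2(X)}\lesssim\beta\log(2l)\|F\|_2$ for all $F:\Z^\Gamma\to\C^l$.
\end{lem}

\begin{proof}
The matrix Carleson embedding theorem \cite{Katz,NPTV} says the following. If positive semidefinite $l\times l$ matrices satisfy $\sum_{I'\subset I}W_{I'}\le|I|\,\mathrm{Id}$ for all dyadic $I$, then $\sum_I\langle W_I\E_IF,\E_IF\rangle\lesssim\log^2(2l)\|F\|_2^2$. This proves the lemma with dyadic averages in place of $\Phi_s$. Up to a constant, the hypothesis holds for every translate of the dyadic grid. Now average over translates.
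\end{proof}

For a finite set $\Sigma\subset(\mathbb Q/\Z)^\Gamma$ and a periodic $w$, put
\[
G^w(\theta)=\E_nw(n)e(-\theta\cdot\gamma(n)),\qquad D^w(y)=\sum_{\theta\in\Sigma}G^w(\theta)e(\theta\cdot y).
\]
The next lemma is a variant of the approximation in \cite{Bou}.

\begin{lem}\label{lem:circle}
Let $w$ be $W$-periodic with $\E|w|\le1$. Let $\Sigma\supset\Sigma(W,Y)$ have denominators at most $Z$, where $Y,Z\ge2$. For $s\ge C(L+\log Z)$, let $\psi_s$ be bumps at scale $s$, and put
\[
\mathcal E_s=\sum_n\psi_s(n)w(n)\delta_{\gamma(n)}-D^w\kappa_s[\psi_s].
\]
Then $\sup_s|\mathcal E_s*f|$ has norm $O(Y^{-c}\log(2W)+2^{-cL}\log Z)$ on $\ell^2$. If all $\psi_s$ have integral zero, the same holds for $\sup_J|\mathcal E_J*f|$.
\end{lem}

\begin{proof}
We first record Bourgain's multi-frequency estimate. Let $\theta$ range over rationals with denominators at most $Z'$, let $|a_\theta|\le1$, and let $s\ge C\log Z'$. Let $m_s$ be supported in $|\xi|\le Z'^{-2}/4$, with $|m_s-m_s(0)|\le z^c$ and $|m_s|\le\min(1,z^{-c})$. Then the multipliers $\sum_\theta a_\theta m_s(\xi-\theta)$ have a maximal function of norm $O(\log Z')$. If $m_s(0)=0$, so do their partial sums. Indeed, for $m_s=\widehat\Phi_s$ cut off to this support, this is Lemma \ref{lem:embed} with $\bc(x)=(e(\theta\cdot x))_\theta$. The general case follows by Plancherel's theorem, since in the two cases respectively
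\begin{equation}\label{eq:cotlar}
\sum_s|m_s-m_s(0)\widehat\Phi_s|^2\lesssim1,\qquad\sum_b\Big|\sum_{s>b}m_s-\widehat\Phi_b\sum_sm_s\Big|^2\lesssim1 .
\end{equation}

Now let $m_s(\xi)=1_{z\le2^{s/4}}\int\psi_s(t)e(-\xi\cdot\gamma(t))\,dt$, and let $\Sigma_l=\Sigma(W,2^l)$. Use \eqref{eq:weyl} away from $\Sigma_{c's}$, with $c'$ small, and Riemann sums near it. Use Poisson summation for $D^w\kappa_s[\psi_s]$. This gives
\begin{align*}
\widehat{\mathcal E}_s(\xi)={}&\sum_{\theta\in\Sigma}G^w(\theta)\big(m_s(1-\widehat\varphi_{s-L})\big)(\xi-\theta)\\
&+\sum_{\log Y<l\le c's}\ \sum_{\theta\in\Sigma_l\setminus(\Sigma_{l-1}\cup\Sigma)}G^w(\theta)m_s(\xi-\theta)+O(2^{-cs}).
\end{align*}
In the first sum, $|m_s(1-\widehat\varphi_{s-L})|\lesssim2^{-cL}\min(z,1/z)^c$. In the second, $|G^w(\theta)|\lesssim2^{-cl}$ by \eqref{eq:weyl}. Apply the first paragraph with $Z'=Z$ and with $Z'=W^d2^l$, and sum.
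\end{proof}

Given phases $P_x$, define
\begin{equation}\label{eq:As}
A_sf(x)=\sum_nK_s(n)e(P_x(n))f(x-\gamma(n)).
\end{equation}

\begin{cor}\label{cor:model}
Let $M\ge2$ and $A\ge1$. There are $Z\le M^{C_A}$ and $L,s_0\le C_A\log M$ with the following property. Let $\Sigma$ consist of all rationals with denominator at most $Z$. Suppose that $P_x=R_x+S_x$, where $R_x$ has denominator at most $M$. Let $J(x)\subset(s_0,\infty)$ satisfy $\|S_x\|_{\max J(x)}\le M$. Put $\kappa_{s,x}=\kappa_s[K_se(S_x)]$. Then
\[
\Big\|\sum_{s\in J(x)}\Big(A_sf(x)-(D^{e(R_x)}\kappa_{s,x})*f(x)\Big)\Big\|_2\lesssim M^{-A}\|f\|_2 .
\]
\end{cor}

\begin{proof}
On $[-2^s,2^s]^k$, expand $e(S_x(t))-1$ in the exponentials $e(2^{-s-2}l\cdot t)$, $l\in\Z^k$. The coefficients can be taken to be $O(M^C2^{s-\max J(x)}(1+|l|)^{-k-2})$. Apply the second part of Lemma \ref{lem:circle} to $K_s$, and the first part to each modulated bump. Then sum over the $M^C$ possible values of $R_x$ modulo $\Z[n]$.
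\end{proof}

\section{Reduction Theorem}\label{sec:red}

\begin{defn}
Let $Q$ be a polynomial on $\Z^\Gamma$. A point $x$ is \emph{$(Q,W,M)$-resonant at scale $s$} if
\[
P_x(n)+Q(x-\gamma(n))=R(n)+S(n),\qquad\text{where } WR\in\Z[n],\quad\|S\|_s\le M .
\]
\end{defn}

Resonance at one scale implies resonance at all smaller scales. The following inverse theorem is proved in Section \ref{sec:inv}. In it, the bump in \eqref{eq:As} need not have integral zero.

\begin{thm}\label{thm:inv}
There are $C_0\ge2$ and a finite-dimensional vector space $\cQ\subset\ker\mathcal L_d$ of polynomials with the following property. Let $H\ge2$ and $M(H)=2^{C_0(\log H)^{C_0}}$. Let $E$ be a subset of a box $I$ of scale $s$, and suppose that
\[
\|1_EA_s\|_{\ell^2\to\ell^2}\ge C_0H^{-1/C_0}.
\]
Then there are $Q\in\cQ$ and $W\le M(H)$ such that at least $|I|/H$ points of $E$ are $(Q,W,M(H))$-resonant at scale $s$.
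\end{thm}

By the standard decomposition of $K$, there are bumps $K_s$ with integral zero such that each truncated sum in Theorem \ref{thm:main} equals some $\sum_{s=1}^tA_sf(x)$, up to $O(\cM_\gamma f(x))$. Fix a finite set $\cX\subset\Z^\Gamma$, and for $x\in\cX$ fix a phase $P_x$ and a truncation $t(x)\ge1$.

\subsection{Selection of the levels}
We use the following case of a theorem of Jiang, Munagala and Wang \cite{JMW}. Finitely many candidates $u$ have costs $w_u>0$, and each voter $x\in\cX$ gives each candidate a score $v_x(u)\ge0$. Then for every budget $B>0$ there is a set $\cU$ of total cost at most $B$ such that, for every candidate $u$,
\[
\#\Big\{x:v_x(u)>\max_{u'\in\cU}v_x(u')\Big\}<32\,w_u|\cX|/B .
\]
Here $\max\emptyset=0$.

Let $j\ge1$ and $M_j=M(2^j)$. A candidate of level $j$ is a triple $u=(I_u,Q_u,W_u)$, where $I_u$ is a dyadic box, $Q_u\in\cQ$ and $W_u\le M_j$. Write $s_u$ and $c_u$ for the scale and corner of $I_u$. The cost is $|I_u|$. For $x\in I_u$, the score is the largest $s\in[1,\min(s_u,t(x))]$ at which $x$ is $(Q_u,W_u,2M_j)$-resonant. The score is $0$ if there is no such $s$, or if $x\notin I_u$.

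Take $B=32\cdot2^j|\cX|$. The conclusion is trivial for candidates of cost greater than $2^j|\cX|$. The others have only finitely many distinct costs and score vectors. We obtain a finite set $\cU_j$ with
\begin{equation}\label{eq:pack}
\sum_{u\in\cU_j}|I_u|\le32\cdot2^j|\cX| .
\end{equation}
Let $\sigma_j(x)$ be the highest score that $x$ gives to a member of $\cU_1,\dots,\cU_j$, and put $\sigma_0=0$. Then for every candidate $(I,Q,W)$ of level $j$,
\begin{equation}\label{eq:NC}
\#\left\{x\in\cX\cap I:\ \begin{array}{l}\sigma_j(x)<\min(s(I),t(x)),\text{ and $x$ is}\\ (Q,W,2M_j)\text{-resonant at scale }\sigma_j(x)+1\end{array}\right\}<2^{-j}|I| .
\end{equation}
Taking $Q=0$ and $W=1$ shows that $\sigma_j(x)=t(x)$ for large $j$. Hence
\[
\Big|\sum_{s=1}^{t(x)}A_sf(x)\Big|\le\sum_{j\ge1}T_jf(x),\qquad T_jf(x)=\sup_{J\subset(\sigma_{j-1}(x),\sigma_j(x)]}|A_Jf(x)| .
\]

\subsection{Construction of exceptional sets}
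Fix $j$, and write $H=2^j$ and $M=2M_j$. Let $I_u^*=\{y:\rho(y-c_u)\le2H2^{s_u}\}$, and let $I_u^{**}$ be the concentric ball of three times the radius. By \eqref{eq:pack} there is $H_1=H^C$ such that at most $H^{-2}|\cX|$ points lie in more than $H_1$ of the balls $I_u^{**}$, $u\in\cU_j$. Call these points \emph{exceptional} at level $j$.

Let $X=X_j$ be the set of non-exceptional $x\in\cX$ with $\sigma_{j-1}(x)<\sigma_j(x)$. For $x\in X$, choose $u(x)\in\cU_j$ with score $\sigma_j(x)$. Put $\cU=\{u(x):x\in X\}$. Then
\begin{equation}\label{eq:overlap}
\sum_{u\in\cU}1_{I_u^*}\le H_1\quad\text{on }\Z^\Gamma .
\end{equation}
Indeed, suppose that several balls $I_u^*$ share a point, and that $I^*_{u(x)}$ is the smallest. Then $x$ lies in all the corresponding $I_u^{**}$.

\begin{prop}\label{prop:l2}
We have $\|T_jf\|_{\ell^2(X)}\lesssim H^{-c}\|f\|_2$.
\end{prop}

\begin{prop}\label{prop:lp}
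For $1<p<\infty$ and $\eps>0$, we have $\|T_jf\|_{\ell^p(X)}\lesssim_{p,\eps}H^\eps\|f\|_p$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By interpolation, $\|T_jf\|_{\ell^p(X_j)}\lesssim2^{-c_pj}\|f\|_p$. Let $\cX$ be any finite set on which $\sup_{P,t}|\sum_{s\le t}A_sf|>\lambda$, and choose $P_x$ and $t(x)$ to witness this. At least half of the points of $\cX$ are exceptional at no level. Summing over $j$ gives $\lambda^p|\cX|\lesssim\|f\|_p^p$. So the operator is of weak type $(p,p)$ for every $1<p<\infty$, and the Marcinkiewicz theorem completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:l2}}\label{sec:l2}

For bounded $H$ the claim follows from Proposition \ref{prop:lp}, whose proof is independent of this section. So let $H$ be large. Put $a(x)=\sigma_{j-1}(x)$, and linearize $T_j$ by intervals $J(x)\subset(a(x),\sigma_j(x)]$. Apply Theorem \ref{thm:inv} with parameter $H/2$ on each dyadic box of scale $s$. By \eqref{eq:NC} at level $j-1$,
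\begin{equation}\label{eq:single}
\|1_{\{x\in X:\,a(x)<s\}}A_s\|_{2\to2}\lesssim H^{-c}.
\end{equation}
Powers of $\log H$ are harmless. We may therefore discard all scales $s\le s_0$, for any $s_0\lesssim\log^CH$. Below, $s_0$ is always taken much larger than the other logarithmic parameters.

\subsection{One cluster of phases}

\begin{lem}\label{lem:tree}
Let $X'\subset X$, $Q\in\cQ$ and $H\le M'\le2^{C\log^CH}$. Suppose that $\hgt_s(P_x+Q(x-\gamma))\le M'$ for all $x\in X'$ and $s\in J(x)$. Then
\[
\|A_{J(x)}f(x)\|_{\ell^2(X')}\lesssim H^{-c}\|f\|_2 .
\]
\end{lem}

\begin{proof}
Replace $f$ by $e(-Q)f$ and $P_x$ by $P_x+Q(x-\gamma)$. This preserves \eqref{eq:NC}, since $\cQ$ is a vector space. So we may assume $Q=0$. Write $P_x=R_x+S_x$, and apply Corollary \ref{cor:model} with $M'$ and $A=1$. We may assume that $L$ is comparable to $\log M'$.

For $\theta\in\Sigma$, let $F_\theta$ be the projection of $e(-\theta\cdot y)f(y)$ to frequencies $|\xi|\le Z^{-2}/4$. Then $F=(F_\theta)$ satisfies $\|F\|_2\le\|f\|_2$. The remaining frequencies are killed by the rapid decay of $\widehat\varphi$. Up to an error of norm $O(H^{-1}\|f\|_2)$, our sum is
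\[
\bc(x)\cdot\sum_{s\in J(x)}\kappa_{s,x}*F(x),\qquad\bc(x)=\big(G^{e(R_x)}(\theta)e(\theta\cdot x)\big)_{\theta\in\Sigma}.
\]
Let $L'$ be a large multiple of $L$. Since $|\bc(x)|\le2^{CL}$, any term bounded by $2^{CL-L'}\cM F$ is negligible.

\emph{A testing condition.} Let $X''=\{x\in X':\|S_x\|_{a(x)+1}\le H\}$. Let $B_s$ be the operator \eqref{eq:As} with phases $R_x$ and a bump of integral one. Suppose that $x\in X''$ is $(Q,W,M_{j-1})$-resonant for the phase $R_x$ at a scale $s>a(x)$. Then it is $(Q,W,2M_{j-1})$-resonant for $P_x$ at scale $a(x)+1$. So, as in \eqref{eq:single},
\[
\|1_{\{x\in X'':\,a(x)<s\}}B_s\|_{2\to2}\lesssim H^{-c}.
\]
Let $I$ have scale $s>s_0$. Apply $B_s$ to $\sum_\theta v_\theta e(\theta\cdot y)$, restricted to a bounded dilate of $I$. This function has norm $O(|I|^{1/2}|v|)$, and the output at $x\in I$ is $\bc(x)\cdot v+O(2^{-s/2}|v|)$. Lemma \ref{lem:embed} now shows that, for all $F'$ and all choices of $\tau(x)>\max(a(x),s_0)$,
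\begin{equation}\label{eq:test}
\|\bc(x)\cdot\Phi_{\tau(x)}F'(x)\|_{\ell^2(X'')}\lesssim H^{-c}L\|F'\|_2 .
\end{equation}
On $X'$ the same holds without the factor $H^{-c}$.

\emph{One scale $s=s(x)\in J(x)$ at each point.} Split
\[
F=\Phi_{s+L'}F+F^s+(1-\Phi_{s-L'})F,\qquad F^s=(\Phi_{s-L'}-\Phi_{s+L'})F .
\]
The last term is negligible, because $\kappa_{s,x}$ is smooth at scale $s-L$.

The first term contributes $\lambda_x\,\bc(x)\cdot\Phi_{s+L'}F(x)$ up to a negligible error, where $\lambda_x=\int K_se(S_x)$. On $X''$ we use \eqref{eq:test}. Off $X''$, van der Corput's lemma gives $|\lambda_x|\lesssim H^{-1/d}$, and we use the version of \eqref{eq:test} on $X'$.

The vector $F^s$ is the one attached to the function $\sum_\theta e(\theta\cdot y)F^s_\theta$. By Corollary \ref{cor:model} and \eqref{eq:single}, its contribution on $\{s(x)=s\}$ has norm $O(H^{-c}\|F^s\|_2)$. Finally $\sum_s\|F^s\|_2^2\lesssim L'\|F\|_2^2$.

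\emph{The remaining scales.} By the previous step we may remove $2L'$ scales from each end of $J(x)$. If any scale remains, then $x\in X''$, and we may replace $\kappa_{s,x}$ by $\kappa_s$ with negligible total error. What is left is a difference of two terms $\bc(x)\cdot\kappa_{>b}*F(x)$. Here $b=b(x)>L'+\max(a(x),s_0)$, and $\kappa_{>b}$ is the sum of $\kappa_s$ over $b<s\le\max_\cX t$. By \eqref{eq:cotlar},
\[
\kappa_{>b}*F=\Phi_b\tilde F+F^{[b]},\qquad\tilde F=\kappa_{>s_0}*F,\qquad\|\tilde F\|_2^2+\sum_b\|F^{[b]}\|_2^2\lesssim\|F\|_2^2 .
\]
Both $\kappa_{>b}$ and the kernel of $\Phi_b$ are Lipschitz at scale $b-L$. So we may replace $F^{[b]}$ by $\Phi_{b-L'}F^{[b]}$, with error $O(2^{CL-L'}(\cM F+\cM\tilde F))$. Apply \eqref{eq:test} to $\tilde F$, and to each $F^{[b]}$ on the set $\{b(x)=b\}$.
\end{proof}

\subsection{Separation of clusters}
Let $\Delta$ be a large power of $M$, to be chosen below. For $x\in X$, $s\in J(x)$ and $0\le i\le\log H_1+1$, put
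\[
\cN_i(x,s)=\big\{v\in\cU:\ s_v\ge s,\ \ \rho(x-c_v)\le6(i+1)2^{s_v},\ \ \hgt_{x,s}(Q_{u(x)}-Q_v)\le\Delta^i\big\}.
\]
These sets increase with $i$ and decrease with $s$. They contain $u(x)$, and have at most $H_1$ elements by \eqref{eq:overlap}. So for each $(x,s)$ there is $i\le\log H_1$ with $|\cN_{i+1}(x,s)|\le2|\cN_i(x,s)|$.

A \emph{trial} is a pair $(i,\mathcal V)$ with $\mathcal V\subset\cU$. It \emph{isolates} $(x,s)$, with \emph{leader} $v$, if
\[
\mathcal V\cap\cN_i(x,s)=\mathcal V\cap\cN_{i+1}(x,s)=\{v\}.
\]
By monotonicity, the scales that a trial isolates at $x$ form an interval, on which the leader is constant.

For each $i\le\log H_1$ and $l\le\log H_1+2$, run $C\log H_1$ independent trials, in which each $v$ is put in $\mathcal V$ independently with probability $2^{-l}$. For suitable $i$ and $l$, each of these isolates a given $(x,s)$ with probability at least $1/16$. As $s$ varies, the tuple $(\cN_i(x,s))_i$ takes at most $H_1^2$ values. So for each $x$, with probability at least $1/2$, every $s\in J(x)$ is isolated by some trial. In that case we split $J(x)$ into disjoint intervals, each isolated by its own trial.

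The expected sum of $|A_{J(x)}f(x)|^2$ over such $x$ is at least half of the full sum. There are only $O(\log^3H)$ trials. We may therefore fix one trial $(i,\mathcal V)$, and assume that it isolates $(x,s)$ for all $s\in J(x)$, with leader $v(x)$. Then, for $s\in J(x)$ and $s'\in J(x')$,
\begin{equation}\label{eq:sep}
v(x)\ne v(x'),\quad s\le s',\quad\rho(x-x')\le6\cdot2^{s'}\quad\Longrightarrow\quad\hgt_{x,s}(Q_{u(x)}-Q_{u(x')})>\Delta^{1/2}.
\end{equation}
Otherwise \eqref{eq:ht} would give $v(x')\in\cN_i(x',s')\subset\cN_{i+1}(x,s)$, which contradicts isolation.

Write $Tf(x)=1_X(x)A_{J(x)}f(x)$. Lemma \ref{lem:tree} applies on $\{v(x)=v\}$, with $Q=Q_v$ and $M'=CM^2\Delta^i$. Thus
\begin{equation}\label{eq:diag}
\|1_{\{v(x)=v\}}T\|_{2\to2}\lesssim H^{-c}.
\end{equation}

\subsection{Almost orthogonality}
Let $g\in\ell^2(X)$. For $\pi=(v,u)$, let $g_\pi$ be the restriction of $g$ to the set $X_\pi=\{v(x)=v,\ u(x)=u\}$. The sets $\Omega_\pi=I_v^*\cap I_u^*$ have overlap at most $H_1^2$. On $X_\pi$, apply Corollary \ref{cor:model} to the phases $P_x+Q_u(x-\gamma)$, with parameter $M$. Taking adjoints, $T^*g_\pi$ differs by at most $H_1^{-5}\|g_\pi\|_2$ in norm from
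\[
\Psi_\pi(y)=e(Q_u(y))\sum_{\theta\in\Sigma}e(\theta\cdot y)\phi_{\pi,\theta}(y),\qquad
\phi_{\pi,\theta}(y)=\sum_xg_{\pi,\theta}(x)\sum_{s\in J(x)}\overline{\kappa_{s,x}(x-y)} .
\]
Here $|g_{\pi,\theta}|\le|g_\pi|$. The new parameters satisfy $Z,2^L\le M^C$ and do not depend on $\Delta$. Both $T^*g_\pi$ and $\Psi_\pi$ are supported in $\Omega_\pi$. By (CZ) and the maximal theorem, the function $U_\pi=\cM g_\pi+\sum_\theta|\phi_{\pi,\theta}|$ satisfies $\|U_\pi\|_2\le M^C\|g_\pi\|_2$.

We claim that, given $A$, we can choose $\Delta$ so that
\begin{equation}\label{eq:cross}
|\langle\Psi_\pi,\Psi_{\pi'}\rangle|\le M^{-A}\sum_{\Omega_\pi\cap\Omega_{\pi'}}U_\pi U_{\pi'}\qquad\text{whenever }v\ne v'.
\end{equation}
To each pair $(x,s)$ with $x\in X_\pi\cup X_{\pi'}$ and $s\in J(x)$, attach the ball $\{\rho(y-x)\le2^{s+1}\}$. It contains the support of the corresponding kernel. Let $L''$ be a large multiple of $\log M$. Cover the supports by the maximal dyadic boxes $B$ that meet no such ball with $s<s(B)+L''$. Summing the gradient bounds of the kernels, we see that $\phi_{\pi,\theta}$ oscillates on $B$ by at most $M^C2^{-L''}\min_B\cM g_\pi$. The same holds for $\pi'$. So the contribution of $B$ is at most
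\[
M^C\Big(2^{-L''}+\max_{\theta,\theta'}\big|\E_{y\in B}\,e\big((Q_u-Q_{u'})(y)+(\theta-\theta')\cdot y\big)\big|\Big)\sum_BU_\pi U_{\pi'} .
\]

Only boxes that meet balls from both families contribute, and these lie in $\Omega_\pi\cap\Omega_{\pi'}$. The parent of such a box meets a ball $(x,s)$ with $s\le s(B)+L''$. The box itself meets a ball $(x',s')$ from the other family, and $s'\ge s(B)+L''\ge s$. So \eqref{eq:sep} applies. By \eqref{eq:ht}, the polynomial in the last display has height at least $\Delta^{1/2}M^{-C}2^{-CL''}$ on $B$. Also $s(B)\ge s_0-L''$. Choose $L''$, and then $\Delta$ and $s_0$. Weyl's inequality gives \eqref{eq:cross}.

Now expand $\|\sum_\pi\Psi_\pi\|_2^2$. For each $v$, bound the terms with both leaders equal to $v$ together, using \eqref{eq:diag}. For the other terms use \eqref{eq:cross} and the overlap bound. We get $\|T^*g\|_2\lesssim H^{-c}\|g\|_2$, which proves Proposition \ref{prop:l2}. \qed

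\section{Proof of Proposition \ref{prop:lp}}\label{sec:lp}

Let $0<\eps<1$. Put $f_u=1_{I_u^*}e(-Q_u)f$. By \eqref{eq:overlap}, $\sum_u|f_u|^q\le H_1|f|^q$ for every $q$. For $x\in X$ and $u=u(x)$, write $P_x+Q_u(x-\gamma)=R_x+S_x$ as in the definition of resonance. Deleting $S_x$ costs
\[
\sum_{s\le\sigma_j(x)}\min\big(1,M2^{s-\sigma_j(x)}\big)\cM_\gamma f(x)\lesssim(\log M)\,\cM_\gamma f(x).
\]
So, with $s_1=H^\eps+\log M\lesssim H^\eps$,
\begin{equation}\label{eq:point}
T_jf(x)\lesssim s_1\cM_\gamma f(x)+\sup_{J\subset[s_1,s_u]}|\mu_J^{e(R_x)}*f_u(x)| .
\end{equation}
Since $e(R_x)$ is $W_u$-periodic, $|\mu_J^{e(R_x)}*f_u|\le\E_{r\bmod W_u}|\mu_J^{w_r}*f_u|$. By \eqref{eq:MST}, the last term in \eqref{eq:point} has norm $O(H_1^{1/p}\|f\|_p)$. This settles the case of bounded $H$, and the case of large $p$.

By interpolation it remains to treat large $H$ and exponents $p$ arbitrarily close to $1$. Fix $q>1$ with $H_1^{1/q'}\le H^{\eps/2}$. Take $p'=mq$, where $m$ is an integer. Constants may now depend on $m$, $q$ and $\eps$.

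\subsection{Very large scales}
Let $Y=M^A$ with $A$ large, and let $V=\lceil M^dY\rceil!$. Apply Lemma \ref{lem:circle} with $\Sigma=V^{-1}\Z^\Gamma/\Z^\Gamma$, $w=e(R)$ and $L=C_A\log M$. It applies to the scales $s\ge s_2$, for some $s_2\le M^{C_A}$. Here
\[
D^w(y)=V^{|\Gamma|}\,\E_{n\bmod V}\,w(n)1_{y\equiv\gamma(n)\bmod V}.
\]
So the main term is dominated by an average of the maximal operators in (CZ), and this average does not depend on $R$ or $u$. Using (CZ) on $\ell^p(\ell^{q'})$, we find that it contributes $O(LH_1^{1/q'}\|f\|_p)$.

The error has norm $O(M^{-cA})$ on $\ell^2$. It has norm $O(L)$ on every $\ell^{p_0}$, $1<p_0<\infty$, by \eqref{eq:MST} and (CZ). For large $A$, its norm on $\ell^p$ is thus at most $M^{-|\Gamma|}H_1^{-1}$. We can now sum over the values of $R$ modulo $\Z[n]$, and take the $\ell^p$ sum over $u$.

\subsection{Intermediate scales}
Every interval in $[s_1,s_2]$ is a union of $O(\log M)$ dyadic intervals, at most two of each length. So we may restrict $J$ to a fixed family $\cJ$ of disjoint intervals in $[s_1,s_2]$.

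We use Tao's form of the Ionescu--Wainger theorem \cite[Theorems 1.4 and 1.7]{Tao}. Let $\mathsf S$ be a finite set of pairwise coprime integers. Let $\Xi_l$ be the set of rational points whose denominator divides a product of at most $l$ distinct elements of $\mathsf S$. Let $(2b)'\le p_0\le2b$ with $b$ an integer, and let $\mathfrak m$ be smooth and supported in $|\xi|\le(8b)^{-1}(\max\mathsf S)^{-2bl}$. Then the multiplier $\sum_{\theta\in\Xi_l}\mathfrak m(\xi-\theta)$ is bounded on Hilbert-valued $\ell^{p_0}$. Its norm is at most $C_{b,l}$ times the norm of $\mathfrak m$ as a multiplier on $L^{p_0}(\R^\Gamma)$. By working on cosets of $U\Z^\Gamma$, we may replace $\Xi_l$ by $\{\theta:U\theta\in\Xi_l\}$, if we divide the support radius by $U$.

Now let $Y=H^A$ and $L=C\log Y$, with $A$ large. Fix an integer $\lambda\ge8A/\eps$. For each prime $\varpi\le Y$, take its largest power not exceeding $Y$. Let $\mathsf S$ consist of these powers for $\varpi>Y^{1/\lambda}$, together with the product of the remaining ones. Then $\log\max\mathsf S\le H^{\eps/4}$, and $\Xi_\lambda$ contains all points with denominator at most $Y$. Put
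\[
\Sigma_u=\{\theta:W_u^d\theta\in\Xi_\lambda\}\supset\Sigma(W_u,Y),\qquad N_1=2^{\lceil H^{\eps/2}\rceil}.
\]
Let $\eta$ be a standard smooth cutoff to $|\xi|\le N_1^{-1/2}$, equal to $1$ on the ball of half that radius. For large $H$ this radius is small enough for every use of Tao's theorem below. Let $\Pi_u$ and $\tilde T_{u,J}$ have the multipliers
\[
\sum_{\theta\in\Sigma_u}\eta(\xi-\theta)\qquad\text{and}\qquad\sum_{\theta\in\Sigma_u}(\eta\widehat\kappa_J)(\xi-\theta),
\]
where $\kappa_J$ is regarded as a function on $\Z^\Gamma$. Finally put
\[
B^wf(x)=\E_{n\in[-N_1,N_1]^k}w(n)f(x-\gamma(n)),\qquad B_uf(x)=1_{u(x)=u}\,B^{e(R_x)}f(x).
\]

Near $\theta\in\Sigma_u$, the multiplier of $B^{w_r}$ is $G^{w_r}(\theta)+O(N_1^{-1/2}+N_1^d|\xi-\theta|)$. So at each scale $s\ge s_1$, the operator $B^{w_r}\tilde T_{u,\{s\}}$ differs from convolution with $D^{w_r}\kappa_s$ by $O(N_1^{-1/2})$ in $\ell^2$ norm. Moreover $s_2N_1^{-1/2}\le Y^{-1}$. Lemma \ref{lem:circle}, with random signs attached to the intervals, now shows that
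\[
\Big(\sum_{J\in\cJ}\big|\mu_J^{w_r}*f-B^{w_r}\tilde T_{u,J}f\big|^2\Big)^{1/2}
\]
has norm $O(Y^{-c})$ on $\ell^2$, with $c$ independent of $A$. It has norm $O(L)$ on any fixed $\ell^{p_0}$, by \eqref{eq:MST}, (CZ) and Tao's theorem. For large $A$, its norm on $\ell^p$ is therefore at most $H_1^{-1}$. In the same way, \eqref{eq:weyl} and the bound $|B_uf|\le\E_r|B^{w_r}f|$ give
\begin{equation}\label{eq:minor}
\|(1-\Pi_u)B_u^*\|_{p'\to p'}\le H_1^{-1}.
\end{equation}

After averaging in $r$, it remains to bound $B_u\tilde T_{u,J}f_u(x)$ with $u=u(x)$ and $J=J(x)\in\cJ$. Let $g\in\ell^{p'}(X)$, and put $b_{u,J}=B_u^*(1_{J(x)=J}\,g)$. For a family $\phi=(\phi_{u,J})$ write
\[
\|\phi\|_*=\Big\|\Big(\sum_u|\phi_u|_{\ell^2(\cJ)}^q\Big)^{1/q}\Big\|_{\ell^{mq}},
\]
and use the same notation for families indexed by $u$ alone. Since $\|(f_u)\|_{\ell^p(\ell^{q'})}\le H^{\eps/2}\|f\|_p$, it suffices by duality to prove
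\begin{equation}\label{eq:dual}
\Big\|\Big(\sum_J\tilde T_{u,J}^*b_{u,J}\Big)_u\Big\|_*\lesssim L\,\|(\Pi_ub_{u,J})\|_*\lesssim L\|g\|_{p'} .
\end{equation}

\emph{The second inequality.} The sum $\sum_{u,J}|b_{u,J}|$ is dominated by an average of translates of $|g|$. So $\|b\|_*\le\|g\|_{p'}$. The functions $1_{I_u^*}(1-\Pi_u)b_{u,J}$ are controlled by \eqref{eq:overlap} and the Hilbert-valued extension of \eqref{eq:minor}. A point outside $I_u^*$ has distance at least $2^{s_1}$ from the support of $b_{u,J}$. At such distances, the kernels of all the $\Pi_u$ are dominated by a single function of $\ell^1$ norm $O(1)$. This controls what is left.

\emph{The first inequality.} A function with spectrum within $N_1^{-1/2}$ of $\Sigma_u$ can be written uniquely as $\phi=\sum_{\theta\in\Sigma_u}e(\theta\cdot x)\phi_\theta(x)$, with each $\phi_\theta$ having spectrum within $N_1^{-1/2}$ of $0$. For $t\in\Z^\Gamma$ put
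\[
\tau_t\phi(x)=\sum_\theta e(\theta\cdot x)\phi_\theta(x-t).
\]
This is a group action. We claim that it is uniformly bounded for $\|\cdot\|_*$. Since $m$ is an integer,
\[
\|\phi\|_*^{mq}=\sum_{u_1,\dots,u_m}\|\phi_{u_1}\otimes\dots\otimes\phi_{u_m}\|_{\ell^q}^q .
\]
Let $U=\prod_iW_{u_i}^d$. The tensor product has spectrum within $mN_1^{-1/2}$ of $\{\theta:U\theta\in\Xi_{m\lambda}\}$. Applying $\tau_t$ to every factor multiplies its Fourier transform by $e(-t\cdot(\xi-\theta))$ near each such $\theta$. By Tao's theorem this is bounded on $\ell^q$, uniformly in $t$ and in the $u_i$. The claim follows.

With $\phi_{u,J}=\Pi_ub_{u,J}$ we have $\tilde T_{u,J}^*b_{u,J}=\sum_t\overline{\kappa_J(-t)}\,\tau_t\phi_{u,J}$. We finish by transference \cite{CW}. Apply $\tau_{t_0}$, and average the $mq$-th power of the norm over $t_0$ in a very large box. For each fixed $x$, apply the dual of the square function estimate in (CZ) to $t\mapsto\tau_t\phi(x)$. Then use the claim once more. This proves \eqref{eq:dual} and Proposition \ref{prop:lp}. \qed

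\section{Proof of Theorem \ref{thm:inv}}\label{sec:inv}

Put $N=2^s$. In this section $n$, $n'$ and $l$ are averaged over $[-N,N]^k$, and $\delta>0$ is small.

\subsection{Control by Gowers norms}
For the purpose of an induction, let $\gamma=(\gamma_1,\dots,\gamma_m)$ be any linearly independent homogeneous integer polynomials, of degrees $1\le d_1\le\dots\le d_m\le d$. We work in $\G=\prod_i\Z/(8N^{d_i})$ with normalized measure. Weyl's inequality and linear independence give the following, for $N^{-c}\le\eta\le1/2$ and every phase $P$:
\begin{equation}\label{eq:few}
|\E_ne(P(n)-\xi\cdot\gamma(n))|\ge\eta\quad\text{for at most $\eta^{-C}$ characters $\xi$ of $\G$.}
\end{equation}

For a list $\bH=(\mathbb H_1,\dots,\mathbb H_r)$ of subgroups and $h\in\prod_i\mathbb H_i$, put
\[
\Delta_hf(x)=\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}f(x+\omega\cdot h),\qquad\|f\|_\bH^{2^r}=\E_{x,h}\Delta_hf(x),
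\]
where $\mathcal C$ is complex conjugation. We write $\G^r$ for the list of $r$ copies of $\G$.

A \emph{system} consists of numbers $g(x,\tau)$ of modulus at most $1$ and phases $P_{x,\tau}$, where $x\in\G$ and $\tau$ lies in a finite probability space. Put
\[
F_n(x)=\E_\tau\,g(x,\tau)e(P_{x,\tau}(n)),\qquad V_{n,n'}(x)=\E_\tau|g(x,\tau)|\,e\big(P_{x,\tau}(n)-P_{x,\tau}(n')\big).
\]
The \emph{dual function} of the system is $F(y)=\E_nF_n(y+\gamma(n))$. With independent copies $\tau_\omega$ of $\tau$, put $\partial P=\sum_\omega(-1)^{|\omega|}P_{x+\omega\cdot h,\tau_\omega}$. Then
\begin{equation}\label{eq:Theta}
\Theta_\bH:=\E_{n,n'}\|V_{n,n'}\|_\bH^{2^r}=\E_{x,h,(\tau_\omega)}|\E_ne(\partial P(n))|^2\prod_\omega|g(x+\omega\cdot h,\tau_\omega)| .
\end{equation}
Consider two statements, each asserted for all systems and all $N\ge\delta^{-C}$:
\begin{itemize}
\item[$\mathrm P(\bH)$:] if $\|F\|_2\ge\delta$, then $\Theta_\bH\ge\delta^C$;
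\item[$\mathrm F(\bH)$:] if $|f|\le1$ and $|\E fF|\ge\delta$, then $\|f\|_\bH\ge\delta^C$.
\end{itemize}

\begin{prop}\label{prop:gowers}
There is $r\ge1$ such that $\mathrm P(\G^r)$ and $\mathrm F(\G^{r+2})$ hold.
\end{prop}

The proof alternates between the two statements. It is modeled on the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}, and Step 3 uses the dual--difference interchange of Peluse and Prendiville \cite{PP}.

\begin{proof}
\emph{Step 1: $\mathrm P(\bH)$ implies $\mathrm F(\bH,\G,\G)$.} Let $|\E fF|\ge\delta$, and put
\[
a(x,\tau)=\E_l\,e(P_{x,\tau}(l))f(x-\gamma(l)).
\]
Then $\E|a|\ge\delta$. Replace $g$ by $\bar a|a|$. Now $\E fF=\E|a|^3\ge\delta^3$, so $\Theta_\bH\ge\delta^C$. In $|g|=\bar aa$, expand the factor $a$, and take the average in $l$ outside the box norm. This gives
\[
\E_{x,h,(\tau_\omega)}|\E_ne(\partial P(n))|^2\,\big|\E_l\,e(\partial P(l))\Delta_hf(x-\gamma(l))\big|\ge\delta^C .
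\]
Where the first factor is large, $\partial P$ has height at most $\delta^{-C}$. After rounding, it takes at most $\delta^{-C}$ values modulo $\Z[n]$. So for one fixed phase $P$,
\[
\E_{x,h}|\E_l\,e(P(l))\Delta_hf(x-\gamma(l))|\ge\delta^C.
\]
By \eqref{eq:few}, for a proportion $\delta^C$ of all $h$, the function $\Delta_hf$ has a Fourier coefficient of size at least $\delta^C$. This gives $\mathrm F(\bH,\G,\G)$.

We now prove $\mathrm P(\G^r)$ by induction on $m$. For $m=0$ it holds with $r=1$, by the Cauchy--Schwarz inequality. Let $m\ge1$. Fix $v\in\Z^k$ with $\gamma_m(v)\ne0$. Let $\mathbf e$ be the vector $\gamma(v)$ with its coordinates of degree less than $d_m$ set to zero. After a unimodular change of the coordinates of degree $d_m$, the vector $\mathbf e$ lies along the last axis. Let $\LL\subset\G$ be that axis.

\emph{Step 2: $\mathrm F(\LL^i)$ holds for some $i\ge2$.} Let $|\E fF|\ge\delta$. For many $x$, the sequence $f(x-\gamma(n))$ correlates with a phase, and so has large $U^{d+1}$ norm. Thus $\E_x\prod_\omega\mathcal C^{|\omega|}f(x-\gamma(n_\omega))$ has mean at least $\delta^C$ over the $(d+1)$-dimensional cubes $(n_\omega)$ in $[-N,N]^k$.

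Let $a_\omega=1+\sum_i2^{i-1}\omega_i$. The set of cubes is almost invariant under $n_\omega\mapsto n_\omega+a_\omega zv$ for $1\le z\le N'=\lfloor\delta^{C'}N\rfloor$. So for some fixed cube,
\[
\Big|\E_x\E_{z\le N'}\prod_\omega\mathcal C^{|\omega|}f\big(x-\gamma(n_\omega+a_\omega zv)\big)\Big|\ge\delta^C .
\]
These polynomials in $z$ have the distinct leading coefficients $-a_\omega^{d_m}\mathbf e$.

We use the following case of \cite[Theorem 1.6]{KKL}. Let $\mathbf P_1,\mathbf P_2,\ldots\in\Z^D[z]$ be finitely many fixed polynomials of degree $b$, with distinct leading coefficients $\beta_i$, and put $\beta_0=0$. Let $f_0,f_1,\dots$ be $1$-bounded functions supported in a cube of side $O(N'^b)$, where $N'\ge\delta^{-C}$. Suppose that $|\sum_y\E_{z\le N'}f_0(y)\prod_{i\ge1}f_i(y+\mathbf P_i(z))|\ge\delta N'^{bD}$. Then $f_1$ has normalized box norm at least $\delta^C$ along $O(1)$ copies of each of the progressions $(\beta_1-\beta_i)[-N'^b,N'^b]$, $i\ne1$.

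Choose a homomorphism $\pi:\Z^D\to\G$ that sends the first basis vector to $\mathbf e$, and the others to the lower order coefficients of our polynomials. These polynomials are then the images of fixed $\mathbf P_\omega$, whose leading coefficients lie on the first axis. Apply the theorem to $f(x+\pi(\cdot))$ and its conjugate on a cube of side $CN'^{d_m}$, with $f_0$ the indicator of a central subcube. Enlarging the progressions in a box norm by bounded factors loses only a constant. So, for a proportion $\delta^C$ of all $x\in\G$, the function $t\mapsto f(x+t\mathbf e)$ has $U^i$ norm at least $\delta^C$ on an interval of length $CN'^{d_m}$. This interval gives a progression of density at least $\delta^C$ in $\LL$. Expanding its indicator in a Fourier series gives $\|f\|_{\LL^i}\ge\delta^C$.

\emph{Step 3: $\mathrm F(\LL,\bH)$ implies $\mathrm P(\bH,\G^{r'})$.} Here $r'$ is given by the induction hypothesis on $\G/\LL$, and $\bH$ has length $r\ge1$. Let $\|F\|_2\ge\delta$. Taking $f=\bar F$ gives $\|F\|_{\LL,\bH}\ge\delta^C$. That is,
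\[
\E_{y,h}\Delta_hF(y)\,\phi_h(y)\ge\delta^C
\]
for some $1$-bounded $\LL$-invariant functions $\phi_h$. Expand only the factor $F(y+h_1+\dots+h_r)$ as an average over $n$. Each of the other factors of $\Delta_hF$ is independent of some $h_i$. For fixed $y$ and $n$, remove these by $r$ applications of the Cauchy--Schwarz inequality, doubling $h$ to $(h^0,h^1)$. A product of functions $\phi_h$ is still $\LL$-invariant. So, with $h=h^1-h^0$,
\[
\E_h\big\|\E_n(\E_\LL\Delta_hF_n)(\cdot+\gamma(n))\big\|_2\ge\delta^C ,
\]
where $\E_\LL$ is the average over cosets of $\LL$.

For each $h$, the function inside the norm is the dual function of a system on $\G/\LL$. Its random parameter consists of $(\tau_\omega)$ and the last coordinate of $x$. The functions that play the role of $V_{n,n'}$ for this system are $\E_\LL\Delta_hV_{n,n'}$. By the induction hypothesis,
\[
\E_h\E_{n,n'}\|\E_\LL\Delta_hV_{n,n'}\|_{\G^{r'}}^{2^{r'}}\ge\delta^C .
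\]
The triangle inequality removes $\E_\LL$, and leaves $\Theta_{\bH,\G^{r'}}\ge\delta^C$.

Start from Step 2, and apply Steps 3 and 1 in turn. Each round removes one copy of $\LL$ and adds only copies of $\G$. This completes the induction.
\end{proof}

\subsection{Finding a polynomial}
Return to the canonical $\gamma$, and put $\delta=H^{-1/C_0}$. This is small, because $\|A_s\|\lesssim1$. From now on, $M$ denotes a quantity of the form $2^{C\log^C(1/\delta)}$, which may increase a bounded number of times. We must find $\delta^C|I|$ points of $E$ that are $(Q,W,M)$-resonant, with $W\le M$. The constants will not depend on $C_0$, which is chosen last.

Approximate the bump by a trigonometric polynomial, and select one term. This adds to all phases a linear polynomial $S$ with $\|S\|_s\le\delta^{-C}$, which is harmless. After replacing $\delta$ by a power, we may assume that
\[
\|1_EA\|_{2\to2}\ge\delta,\qquad Af(x)=\E_ne(P_x(n))f(x-\gamma(n)).
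\]
Translate so that $c_I=0$. Only the values of $f$ on $\tilde I=\prod_\alpha[-N^{|\alpha|},2N^{|\alpha|}]$ matter. We regard $\tilde I$ as a subset of $\G$.

Let $A^0$ be the average with zero phases. By \eqref{eq:few}, $\|1_SA^0\|\le\eta+\eta^{-C}(|S|/|\G|)^{1/2}$ for $S\subset\G$. Since $|S|/|\G|\gtrsim N^{-C}$ for nonempty $S$, this gives
\begin{equation}\label{eq:improve}
\|1_SA^0\|+\|A^01_S\|\lesssim(|S|/|\G|)^c .
\end{equation}
In particular $|E|\ge\delta^C|I|$. Every point is $(0,1,N^d)$-resonant, so we are done if $N\le M$. We may thus assume that $N$ exceeds any fixed power of the quantities $M$ below.

Take unit vectors that nearly attain the norm of $1_EA$. By \eqref{eq:improve}, we may delete the sets where they exceed $\delta^{-C}$. This proves the implication
\begin{equation}\label{eq:bounded}
\|1_EA\|\ge\delta\ \Longrightarrow\ \|F\|_2\ge\delta^C\text{ for some $1$-bounded $g$ supported in $E$,}
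\end{equation}
where $F$ is the dual function of the system $(g(x),P_x)$.

With $r$ from Proposition \ref{prop:gowers}, let $\cQ$ be the space of polynomials in $\ker\mathcal L_d$ of degree at most $r+1$. This space is translation invariant.

\begin{lem}\label{lem:quasi}
If $\|1_EA\|\ge\delta$, then there is $Q\in\cQ$ with $\hgt_s(P_x+Q(x-\gamma))\le M$ for at least $|I|/M$ points $x\in E$.
\end{lem}

\begin{proof}
We use the terminology of \cite{Leng}. Call a nilsequence $\phi(\mathsf g(y)\Lambda)$ on $\mathsf G/\Lambda$ \emph{admissible} if it has bounded degree, dimension at most $\log M$, and complexity and Lipschitz norm at most $M$. We need three known results.
\begin{enumerate}
\item A $1$-bounded function on an interval with $U^{r+2}$ norm at least $\delta^C$ has correlation at least $1/M$ with an admissible nilsequence of degree $r+1$ \cite{LSS}.
\item Let an admissible nilsequence of step $t$ have a nonzero vertical frequency $\xi$ of size at most $M$. Suppose that its mean over a product of intervals of lengths $N_i$ has modulus at least $1/M$. Then, for a larger $M$, either $\min N_i\le M$, or there are horizontal characters $\eta_i$ of size at most $M$, at most $\dim\mathsf G$ in number, with the following properties. Each $\eta_i\circ\mathsf g$ has $C^\infty[\vec N]$ norm at most $M$, and $\xi$ annihilates all commutators of $t$ elements of $\mathsf G'=\bigcap\ker\eta_i$ \cite[Theorem 4]{Leng}.
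\item Suppose that horizontal characters $\eta_i$ of size at most $M$ satisfy $\hgt_I(\eta_i\circ\mathsf g)\le M$. Then, for a larger $M$, there is a factorization into polynomial sequences $\mathsf g=\epsilon\,\mathsf g'\mathsf g''$. Here $\epsilon$ is $M$-smooth on $\tilde I$, $\mathsf g'$ takes values in $\mathsf G'=\bigcap\ker\eta_i$, and $\mathsf g''$ is $M$-rational and has period at most $M$ modulo $\Lambda$. See \cite[Proposition 9.2]{GT}, and \cite[Appendices A and B]{Leng} for the dependence on the dimension.
\end{enumerate}

Take $F$ from \eqref{eq:bounded}. By $\mathrm F(\G^{r+2})$ with $f=\bar F$, its $U^{r+2}$ norm is at least $\delta^C$. It is supported in $\tilde I$. Expansion in the mixed base $(8N^{|\alpha|})_\alpha$ is a linear map $\Z^\Gamma\to\Z$. This map is a Freiman $2$-isomorphism of $\tilde I$ onto a dense subset of an interval. So (1) gives an admissible nilsequence $\Psi(y)=\phi(\mathsf g(y)\Lambda)$ on $\Z^\Gamma$ with
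\begin{equation}\label{eq:nil}
\E_{x\in I}1_E(x)|A\Psi(x)|\ge1/M .
\end{equation}

Suppose that its step $t$ is at least $2$. We show that \eqref{eq:nil} also holds for an admissible nilsequence of smaller step, still of degree at most $r+1$. By Fourier expansion we may assume that $\phi$ has a vertical frequency $\xi$. If $\xi=0$, pass to the quotient.

Otherwise, for each $x$ at which $|A\Psi(x)|$ is large, apply (2) to the sequence
\[
n\longmapsto\big(\mathsf g(x-\gamma(n)),P_x(n)\big)\in\mathsf G\times\R .
\]
This is a polynomial sequence for a filtration of bounded degree. Pigeonhole the characters, so that they are the same for $|I|/M$ points $x$. If one of them involves the factor $\R$, use it to eliminate that factor from the others, and discard it. We obtain characters $\eta_i$ of $\mathsf G$ whose joint kernel $\mathsf G'$ is the projection of the original joint kernel. Since $\R$ is central and $t\ge2$, the frequency $\xi$ annihilates all commutators of $t$ elements of $\mathsf G'$. Moreover $\hgt_s(\eta_i(\mathsf g(x-\gamma)))\le M$ for $|I|/M$ points $x$. Lemma \ref{lem:fiber} for $\mathcal L_0$ gives $\hgt_I(\eta_i\circ\mathsf g)\le M$.

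Apply (3). Partition $\tilde I$ into at most $M$ products of progressions, on each of which $\epsilon$ is nearly constant and $\mathsf g''\Lambda$ is constant. On each cell, $\Psi$ is close to an admissible nilsequence on $\mathsf G'$. This nilsequence is invariant under the $t$-th term of the lower central series of $\mathsf G'$, so it descends to step at most $t-1$. One cell retains \eqref{eq:nil}, with a larger $M$. Approximate the indicator of that cell in $L^1$ by a sum of at most $M$ linear exponentials, and select one of them. Multiplication by a linear exponential keeps the step at most $t-1$.

After boundedly many repetitions the group is abelian. A Fourier expansion then gives \eqref{eq:nil} with $\Psi=e(Q)$ and $\deg Q\le r+1$. Weyl's inequality gives the required height bound. Since $P_x$ has degree at most $d$, Lemma \ref{lem:fiber} for $\mathcal L_d$ and \eqref{eq:ht} allow us to replace $Q$ by an element of $\cQ$.
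\end{proof}

\subsection{Passing to a single polynomial}
Lemma \ref{lem:quasi} gives only a quasipolynomial proportion of points. We recover a polynomial proportion by an argument of the kind known as operator norm localization \cite{CTWY}.

\begin{lem}\label{lem:cluster}
There are $E'\subset E$ and $Q\in\cQ$ with $\|1_{E'}A\|\ge\delta/4$ and $\hgt_s(P_x+Q(x-\gamma))\le M$ for all $x\in E'$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:quasi} repeatedly, with $\delta/2$. We obtain at most $M$ disjoint sets $E_i\subset E$ and polynomials $Q_i$, with $\hgt_s(P_x+Q_i(x-\gamma))\le M$ on $E_i$, such that the operators $A_i=1_{E_i}A$ satisfy $\|\sum A_i\|\ge\delta/2$. Fix this $M\ge10/\delta$ for the rest of the proof.

Write $A_if=A_i'(1_{\tilde I}e(-Q_i)f)$, so that the phases of $A_i'$ have height at most $M$. Let $\Pi$ be the projection onto the characters $\xi$ of $\G$ with $\hgt_s(\xi\cdot\gamma)\le M^{C_1}$. Round the phases of $A_i'$ to $M^C$ values, and apply Weyl's inequality to each. This gives $\|A_i'(1-\Pi)\|\le M^{-5}$ for large $C_1$. The matrix $\Pi1_{\tilde I}e(Q_{i'}-Q_i)\Pi$ has $M^C$ entries, and each is a Weyl sum over $\tilde I$. So there is $C_2$ with
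\[
\|A_iA_{i'}^*\|\le M^{-4}\qquad\text{unless}\quad\hgt_I(Q_i-Q_{i'})\le M^{C_2}.
\]

Call $i$ and $i'$ adjacent in the latter case. Let $B$ be the sum of $A_iA_{i'}^*$ over adjacent pairs. It is self-adjoint, and $\|B\|\ge\delta^2/5$. Put $t=\lceil\log M\rceil$. Let $E^{(i)}$ be the union of the sets $E_{i'}$ with $i'$ within $t$ steps of $i$. Then
\[
\|B\|^t=\|B^t\|\le M\max_i\|B^t1_{E_i}\|\le M\max_i\|1_{E^{(i)}}B1_{E^{(i)}}\|^t .
\]
So for some $i$, we have $\|1_{E^{(i)}}A\|^2\ge\delta^2/10-M^{-2}\ge\delta^2/16$. Take $E'=E^{(i)}$ and $Q=Q_i$. On $E'$ the heights are $O(M^{1+C_2t})$, which is again quasipolynomial.
\end{proof}

\subsection{Passing to a single denominator}
For $x\in E'$, write $P_x+Q(x-\gamma)=R_x+S_x$, where $R_x$ has denominator $q(x)\le M$ and $\|S_x\|_s\le M$. It remains to find a quasipolynomial $W$ that is divisible by $q(x)$ for $\delta^C|I|$ points $x\in E'$.

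Apply \eqref{eq:bounded} and $\mathrm P(\G^r)$ to the phases $R_x+S_x$ on $E'$. By \eqref{eq:Theta}, a proportion $\delta^C$ of the cubes $(x+\omega\cdot h)_\omega$ lie in $E'$ and satisfy $\hgt_s(\partial R+\partial S)\le\delta^{-C}$. Since $N$ is large, $\partial R$ then has denominator $b\le\delta^{-C}$. Pigeonhole $b$, and call the resulting cubes \emph{good}. There is $\eta=\delta^C$ such that, for a proportion $\eta$ of all $x\in\G$, a proportion $\eta$ of all $h$ give good cubes.

For $x\in E'$, let $\mathcal S(x)$ be the set of prime powers that divide $q(x)$ but not $b$. For $x\notin E'$, put $\mathcal S(x)=\emptyset$. Then $|\mathcal S(x)|\le\nu$, where $\nu=\lceil\log M\rceil+2^{r2^{r+1}}$. On a good cube,
\begin{equation}\label{eq:cover}
\mathcal S(x)\subset\bigcup_{\omega\ne0}\mathcal S(x+\omega\cdot h).
\end{equation}
For a set $T$ of prime powers, let $\pi(T)$ be the proportion of $y\in\G$ with $T\subset\mathcal S(y)$. If $\pi(T)>0$, put
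\[
\overline T=\{z:\pi(T\cup\{z\})\ge\pi(T)/\nu\}.
\]
Then $T\subset\overline T$. Also $|\overline T|\le\nu^2$, because $\sum_z\pi(T\cup\{z\})\le\nu\pi(T)$.

Fix one of the points $x$ above. Start with all its good $h$, and with empty sets $T_\omega$ for $\omega\ne0$. Suppose that some $z\in\mathcal S(x)$ lies in no $\overline{T_\omega}$. By \eqref{eq:cover}, there is $\omega$ such that $z\in\mathcal S(x+\omega\cdot h)$ for a proportion at least $2^{-r}$ of the remaining $h$. Add $z$ to $T_\omega$, keep only those $h$, and repeat.

For uniformly distributed $h$, the point $x+\omega\cdot h$ is uniformly distributed. So after $t$ steps,
\[
\eta2^{-rt}\le\pi(T_\omega)\le\nu^{-|T_\omega|}\qquad\text{for every }\omega\ne0 .
\]
Some $T_\omega$ has at least $t2^{-r}$ elements. By the choice of $\nu$, it follows that
\[
2^{rt}\le\nu^{t/2^{r+1}}\le1/\eta .
\]
So the process stops after at most $t_0$ steps, where $\nu^{t_0}\le\eta^{-C}$. At that time $\mathcal S(x)\subset\bigcup_\omega\overline{T_\omega}$, and $\pi(T_\omega)\ge\eta^2$ for all $\omega$.

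Finally, $\sum_{|T|\le t_0}\pi(T)\le(\nu+1)^{t_0}\le\eta^{-C}$. So at most $\eta^{-C}$ tuples $(T_\omega)$ can arise, and one of them serves a proportion $\eta^C$ of all $x$. For these $x$, the denominator $q(x)$ divides
\[
W=b\prod_{\omega\ne0}\prod_{z\in\overline{T_\omega}}z\le bM^{2^r\nu^2}.
\]
This is quasipolynomial in $1/\delta$, and Theorem \ref{thm:inv} is proved. \qed

\section{Proof of Corollaries \ref{cor:cont} and \ref{cor:WW}}\label{sec:cor}

By transference \cite{Cal}, Theorem \ref{thm:main} holds for every measure preserving action of $\Z^\Gamma$ on a $\sigma$-finite space.

\begin{proof}[Proof of Corollary \ref{cor:cont}]
We may assume that $\mathbf p=\mathbf L\gamma$ with $\mathbf L$ linear. For $\eps>0$, let $y\in\Z^\Gamma$ act on $\R^m$ as translation by $\mathbf L((\eps^{|\alpha|}y_\alpha)_\alpha)$. Use the kernel $\eps^kK(\eps\,\cdot)$. The resulting sums are Riemann sums of mesh $\eps$ for the integrals in question, and their bounds do not depend on $\eps$. For Schwartz $f$, let $\eps\to0$ and apply Fatou's lemma.
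\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:WW}]
It suffices to treat $P\in\mathcal P_d$ for each $d$. Consider smooth radial decreasing cutoffs that equal $1$ for $|y|\le1/2$ and $0$ for $|y|\ge1$. Let $(\chi_s)$ alternate between two of them. Then
\[
K_s=K\cdot\big(\chi_s(2^{-s}\cdot)-\chi_{s-1}(2^{1-s}\cdot)\big)
\]
are bumps with integral zero.

We first work on $\Z^\Gamma$. Let $\cX$ be a finite set of points $x$ such that, for some phase $P_x$, there are $l$ disjoint intervals $J\subset[1,t(x)]$ with $|A_Jf(x)|>\lambda$. Perform the construction of Section \ref{sec:red}. Let $V_j(x)$ be the $3$-variation of the partial sums of $A_sf(x)$ over $\sigma_{j-1}(x)<s\le\sigma_j(x)$.

As in \eqref{eq:point}, $V_j$ is bounded on $X_j$ by $C_j\cM_\gamma f$ plus the $3$-variation of the partial sums of $\mu_s^{e(R_x)}*f_{u(x)}$. There are $O_j(1)$ values of $R_x$ modulo $\Z[n]$, and each amounts to a linear modulation of $f_u$. Under our hypothesis on $K$, the $3$-variation of the truncations of a discrete singular Radon transform is bounded on $\ell^2$ \cite{MST2}. Our smooth truncations are averages of sharp ones. Hence $\|V_j\|_{\ell^2(X_j)}\le C_j\|f\|_2$.

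At each $x\in\cX$, either $\sum_{j>j_0}T_jf(x)\ge\lambda/2$, or $\sum_{j\le j_0}V_j(x)\ge l^{1/3}\lambda/2$. By Proposition \ref{prop:l2},
\[
|\cX|\lesssim\big(2^{-cj_0}+C_{j_0}l^{-2/3}\big)\lambda^{-2}\|f\|_2^2 .
\]
Transfer this inequality to the given action. Let $l\to\infty$, and then $j_0\to\infty$. It follows that for $f\in L^2$ and almost every $x$, the sums truncated by $\chi_s(2^{-s}\cdot)$ converge for all $P$. Because the cutoffs alternate, both cutoffs give the same limit.

Now let $f$ be bounded, with support of finite measure. Given $\eps>0$, there is a finite set of cutoffs such that every sufficiently large sharp truncation is within $\eps$ of one of the corresponding smooth truncations, uniformly in $P$. This proves the corollary for such $f$. These functions are dense in $L^p$, so the maximal inequality gives the general case.
\end{proof}

\end{document}
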